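\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand\eps{\varepsilon}
\newcommand\R{\mathbf{R}}
\newcommand\Z{\mathbf{Z}}
\newcommand\A{\mathbb{A}}
\newcommand\FF{\mathbb{F}}
\newcommand\CC{\mathcal{C}}
\newcommand\UU{\mathcal{U}}
\newcommand\VV{\mathcal{V}}
\newcommand\T{\mathsf{T}}
\newcommand\dd{\mathfrak{d}}
\newcommand\trdeg{\operatorname{trdeg}}
\newcommand\rk{\operatorname{rk}}

\begin{document}

\title[The inverse Kakeya problem over finite fields]{The inverse Kakeya problem for algebraic varieties over finite fields}
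\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a factor $|F|^\eps$, the size of the union of an arbitrary family of varieties of bounded degree over an arbitrary finite field $F$. The members of the family can always be enclosed in sets $W_i \subset F^n$, defined by boundedly many equations of bounded degree in $x$ and boundedly many of its Galois conjugates, in such a way that
$$ \sum_i |W_i| \leq C |F|^\eps \Big| \bigcup_V V(F) \Big|.$$
All bounds are independent of $F$, including its characteristic. This gives a necessary and sufficient form of the Wolff axioms for the Kakeya maximal estimate, in every dimension. We also answer, up to $|F|^\eps$, a question of Ellenberg and Hablicsek on unions of lines in $F^3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite field. Dvir \cite{dvir} proved Wolff's conjecture \cite{wolff} that a family of lines in $F^n$, one in each direction, covers a positive proportion of the space. Ellenberg, Oberlin and Tao \cite{eot} extended this to algebraic curves and to maximal functions. One form of their result is the following.

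\begin{theorem}[Nikodym maximal estimate for curves, {\cite[\S 4]{eot}}]\label{eot-thm}
Let $n,d \geq 1$ and $f: F^n \to \R$. Put $f^*(x) := \sup_{\gamma \ni x} \sum_{v \in \gamma(F)} |f(v)|$, where $\gamma$ ranges over irreducible curves of degree at most $d$. Then $\|f^*\|_{\ell^n(F^n)} \leq C_{n,d} |F| \|f\|_{\ell^n(F^n)}$.
\end{theorem}

Having distinct directions is a sufficient condition for a family of lines to have a large union. This paper concerns the inverse problem: if a family of lines, curves or varieties has a small union, what is the reason?

One possible reason is that many members lie in a variety of low degree, such as a plane or a quadric in $F^4$ \cite{tao4}. The \emph{polynomial Wolff axioms}, introduced for tubes in $\R^n$ by Guth and Zahl \cite{gz-wolff}, are designed to exclude this. Over finite fields there are other reasons. If $F$ has an automorphism $\sigma$ of order two, then the Heisenberg surface
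$$ \{ (x,y,z) \in F^3 : x - x^\sigma + y z^\sigma - z y^\sigma = 0 \} $$
has about $|F|^{5/2}$ points and contains $|F|^2$ lines, few of which are coplanar \cite{mt}, \cite{eh}. Twisted examples need not come from subfields. For any automorphism $\sigma$, the set
$$ \{ (x,y) \in F^3 \times F^3: x_1 y_1^\sigma + x_2 y_2^\sigma + x_3 y_3^\sigma = 1\} $$
has about $|F|^5$ points and contains $\gg |F|^6$ lines. Our main theorem says that equations of this kind account for everything.

\begin{definition}[Frobenius varieties]
A \emph{Frobenius variety of complexity at most $C$} is a set of the form
$$ W = \{ x \in F^n : Q_i(x^{\sigma_1},\ldots,x^{\sigma_k}) = 0 \text{ for } 1 \leq i \leq l \},$$
where $k,l \leq C$, the $\sigma_j$ are automorphisms of $F$ acting coordinatewise, and the $Q_i$ are polynomials over $F$ of degree at most $C$.
\end{definition}

\begin{theorem}[Inverse Kakeya theorem]\label{main-thm}
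For all $n,d \geq 1$ and $\eps > 0$ there is a constant $C = C_{n,d,\eps}$ with the following property. Let $F$ be any finite field, and let $\CC$ be any family of geometrically irreducible varieties in $\A^n$, defined over $F$ and of degree at most $d$. Then there are Frobenius varieties $W_1,\ldots,W_J$ of complexity at most $C$ such that $V(F)$ is contained in some $W_i$ for every $V \in \CC$, and
\begin{equation}\label{main-eq}
\sum_{i=1}^J |W_i| \leq C |F|^\eps \Big| \bigcup_{V \in \CC} V(F) \Big|.
\end{equation}
\end{theorem}

The union has at most $\sum_i |W_i|$ elements for any such cover, so the theorem determines its size up to the factor $C|F|^\eps$. Combined with Theorem \ref{eot-thm}, it gives the Kakeya set and maximal estimates with no hypothesis on directions.

\begin{corollary}[Kakeya estimates under the Frobenius--Wolff axioms]\label{max-cor}
Let $n,d,\eps,C,F,\CC$ be as in Theorem \ref{main-thm}, with $\CC$ a family of curves. Suppose that every Frobenius variety $W$ of complexity at most $C$ contains $\gamma(F)$ for at most $A|W|/|F|$ curves $\gamma \in \CC$. Then
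$$ \Big|\bigcup_{\gamma \in \CC} \gamma(F)\Big| \gg A^{-1} |F|^{1-\eps} |\CC|,$$
and for all $f: F^n \to \R$ we have
\begin{equation}\label{max-eq}
\sum_{\gamma \in \CC} \Big( \sum_{v \in \gamma(F)} |f(v)| \Big)^n \ll A |F|^{n-1+\eps} \|f\|_{\ell^n(F^n)}^n.
\end{equation}
\end{corollary}

\begin{remark}
Taking $f = 1_W$ shows that, for large $|F|$, the hypothesis is also necessary for \eqref{max-eq}, up to a factor $O(|F|^\eps)$. A prime field has no nontrivial automorphisms. In that case the corollary is the finite field version, in all dimensions, of the conjecture of Guth and Zahl that the polynomial Wolff axioms suffice for the Kakeya estimates.
\end{remark}

In three dimensions the obstructions can be analysed completely. Consider $|F|^2$ lines in $F^3$, at most $|F|$ of them in any plane, where $|F| = p^m$. Wolff's argument shows that the union has $\gg |F|^{5/2}$ points, which is sharp for even $m$. Ellenberg and Hablicsek \cite{eh} proved the bound $\gg |F|^3$ for $m=1$. For $m>1$ they found examples of size about $|F|^{3-1/\ell}$, where $\ell$ is the least prime factor of $m$, and asked whether these are optimal. We show that the exponent is correct.

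\begin{theorem}[Unions of lines in $F^3$]\label{eh-thm}
Let $|F| = p^m$, and let $\ell$ be the least prime factor of $m$, with $\ell = \infty$ if $m=1$. Let $\CC$ be a family of lines in $F^3$, at most $|F|$ of which lie in any plane. Then for every $\eps > 0$,
$$ \Big| \bigcup_{\gamma \in \CC} \gamma(F) \Big| \geq c_\eps |F|^{-\eps} \min\big( |F| |\CC|, \ |F|^{3 - 1/\ell} \big),$$
where $c_\eps > 0$ depends only on $\eps$.
\end{theorem}

\begin{remark}
The closest earlier results are of two kinds. In three dimensions, the theory of flat points and ruled surfaces produces obstructions of bounded degree \cite{gk}, \cite{eh}, \cite{gz-ruled}. It requires the auxiliary polynomial to have degree less than the characteristic, and so does not apply to a field such as $\mathbf{F}_{2^m}$. In all dimensions and over all fields, Walsh \cite{walsh} showed that many incidences force concentration in some algebraic variety, but with no uniform bound on its degree.
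\end{remark}

Theorem \ref{main-thm} is proved in Sections \ref{limit-sec}--\ref{general-sec}. We first pass to an ultraproduct, and study one generic point $x$ of one variety $V$. For a finite set $\Lambda$ of automorphisms, the polynomial method shows that the conjugates $(x^\sigma)_{\sigma \in \Lambda}$ lie on a formal germ of controlled dimension. This germ may vary with the conjugates outside $\Lambda$. We use the commutativity of the Galois group to choose $\Lambda$, and to enlarge the germ slightly, so that it no longer does. Finally, chains of curves in a formal germ sweep out an algebraic variety of no larger dimension, and its equations define $W_i$. Section \ref{variants-sec} contains the proofs of Corollary \ref{max-cor} and Theorem \ref{eh-thm}.

Several ingredients are borrowed. Treating $x$ and $x^{p^\tau}$ as independent variables comes from the method of Stepanov and Bombieri \cite{bombieri}. The limiting setup is modelled on Hrushovski's work on Frobenius automorphisms and pseudofinite dimension \cite{hr-frob}, \cite{hr-dim}. Section \ref{formal-sec} adapts to formal germs, in any characteristic, the chain arguments used by Nadel \cite{nadel} and Campana \cite{campana} to bound Fano varieties. The random ordering in Lemma \ref{closed-lem} is a device from entropy theory \cite{kieffer}.

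\subsection{Notation}
We write $q = p^m = |F|$. The notations $X \ll Y$ and $X = O(Y)$ mean $X \leq CY$ with $C$ independent of $F$ and of the family $\CC$. For a tuple $y$ and a field $K$, we write $\trdeg(y/K)$ for the transcendence degree of $K(y)$ over $K$. We use freely Bezout's theorem, the bound $O(Dq^r)$ for the number of $F$-points on a variety of degree $D$ and dimension $r$, and the fact that the ideal of a variety of bounded degree is generated in bounded degree. The facts we need about derivations are collected in Appendix \ref{app}.

\section{Passing to the limit}\label{limit-sec}

Fix $n$ and $d$. Suppose we are given finite fields $F_\nu$ and families $\CC_\nu$ as in Theorem \ref{main-thm}, for $\nu = 1,2,\ldots$, and write $P = P_\nu := \bigcup_{V \in \CC_\nu} V(F_\nu)$. Suppose also that $\VV$ is an ultrafilter on the set of pairs $(\nu,V)$ with $V \in \CC_\nu$, along which $q \to \infty$. We may assume that $r := \dim V$ is constant. By the Lang--Weil estimate \cite{lw}, $|V(F)| = (1+o(1))q^r$.

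Call a set of triples $(\nu,V,x)$ with $x \in V(F)$ \emph{negligible} if its fibre over $(\nu,V)$ has size $o(q^r)$ along $\VV$. The negligible sets form a proper ideal. We choose an ultrafilter $\UU$ on the triples that contains no negligible set; it projects to $\VV$.

A \emph{quantity} is a function of $(\nu,V,x)$, whose values may be numbers, sets, polynomials and so on. Assertions about quantities are understood to hold on a member of $\UU$, and limits are taken along $\UU$. An object is \emph{fixed} if it does not depend on $(\nu,V,x)$. The $F$-valued quantities form a perfect field $\FF$, and we regard $x$ as a point of $\FF^n$. If $p$ is bounded, then $\FF$ has characteristic $p$ and we put $\varpi := p$. Otherwise $\FF$ has characteristic zero and we put $\varpi := 1$.

\begin{definition}[Parameters]
A quantity is \emph{determined by $x$} if, for every fixed $\eta>0$, there is a member of $\UU$ on which it takes at most $q^\eta$ values for each $(\nu,x)$. A \emph{parameter} is a quantity that is determined by $x$ and is a function of $(\nu,V)$ alone. We set
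$$ \delta := \inf_X \lim \frac{\log |X|}{\log q},$$
where $X$ ranges over the parameters that are subsets of $F^n$ containing $x$.
\end{definition}

Any function of $\nu$ and finitely many parameters is a parameter. In particular, the $F$-valued parameters form a perfect subfield $\FF_0$ of $\FF$. The set $P$ is a parameter, so $\delta \leq \lim \log_q |P|$.

\begin{lemma}[Parameters take few values]\label{few-lem}
Let $c$ be a parameter and let $\eta > 0$. On some member of $\VV$, the parameter $c$ takes at most $q^{\eta - \delta}|P|$ values for each $\nu$.
\end{lemma}

\begin{proof}
Take $E \in \UU$ on which $c$ has at most $q^{\eta/2}$ values for each $(\nu,x)$. For a given $\nu$ and a value $b$, let $X_b$ be the set of $x$ that occur in a triple of $E$ with $c=b$. Then $\sum_b |X_b| \leq q^{\eta/2}|P|$. On the other hand, $X_c$ is a parameter containing $x$, so $|X_c| \geq q^{\delta - \eta/2}$ on a member of $\VV$.
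\end{proof}

A \emph{level} is a function of $(\nu,V)$ with values in $\Z/m\Z$. Since $m = q^{o(1)}$, every level is a parameter. The levels form an abelian group $\tilde\Gamma$. Each level $\tau$ gives an automorphism $\sigma_\tau(a) = a^{p^\tau}$ of $\FF$ that preserves $\FF_0$. We write $x_\tau := \sigma_\tau x$ and $x_\Lambda := (x_\tau)_{\tau \in \Lambda}$.

\begin{lemma}[Genericity]\label{gen-lem}
Let $\tau$ be a level.
\begin{itemize}
\item[(i)] Let $G$ be a polynomial over $F$ of degree $o(q)$ that depends only on $(\nu,V)$. If $G(x_\tau)=0$, then $G$ vanishes identically on $\sigma_\tau V$.
\item[(ii)] Let $G_1,G_2,\ldots$ be a list of polynomials of maximal degree $o(q)$, not all vanishing at $x_\tau$, and suppose that the list is a parameter. Then the first index $i$ with $G_i(x_\tau) \neq 0$ is a parameter.
\end{itemize}
\end{lemma}

\begin{proof}
If $G$ does not vanish on $\sigma_\tau V$, then it has $o(q^r)$ zeros in $\sigma_\tau V(F)$, which gives (i). The index in (ii) is clearly determined by $x$. By (i) it equals the first index for which $G_i$ does not vanish on $\sigma_\tau V$, and this depends only on $(\nu,V)$.
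\end{proof}

When $p$ is bounded, $x_{\tau+1} = x_\tau^p$ is an algebraic function of $x_\tau$. We therefore put $\Gamma := \tilde\Gamma/\Z$ if $p$ is bounded, and $\Gamma := \tilde\Gamma$ otherwise. We choose a representative in $\tilde\Gamma$ for each element of $\Gamma$, with $0$ representing $0$, and denote it by the same letter. When used as an exponent, it is taken in $[0,m)$. Then $p^\tau = o(q)$ for every $\tau \in \Gamma$.

A \emph{box} is a subset of $\Gamma$ of the form $\{0,\ldots,k-1\}^a \times H$, inside a finitely generated subgroup identified with $\Z^a \times H$, where $H$ is finite. Every box contains $0$ and tiles $\Gamma$ by translations. For every finite $A \subset \Gamma$ there are boxes $\Phi$ in which the proportion of $s \in \Phi$ with $s + A \subset \Phi$ is as close to $1$ as we please.

The main result of the next two sections is

\begin{proposition}[Limiting form of the theorem]\label{limit-prop}
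For every $\eta>0$ there is a box $\Lambda$ such that $\trdeg(x_\Lambda/\FF_0) \leq (\delta + \eta)|\Lambda|$.
\end{proposition}

To pass between dimensions and cardinalities we use a Rokhlin-type lemma.

\begin{lemma}[Tiling the digits]\label{tile-lem}
Let $\Lambda$ be a box and let $\eta>0$. There are parameters $w \geq 1$ and $S \subset \Z/m\Z$ such that $p^w \to \infty$, the residues
$$ s + \tau + i \qquad (s \in S, \ \tau \in \Lambda, \ 0 \leq i < w) $$
are distinct, and there are at least $(1-\eta)m$ of them.
\end{lemma}

\begin{proof}
First let $w$ be fixed, with $w=1$ if $p$ is unbounded. The subgroup in the definition of $\Lambda$ has a finitely generated preimage $\Z^a \times H$ in $\tilde\Gamma$, and this preimage is tiled by translates of $\Lambda + \{0,\ldots,w-1\}$. Evaluating its generators at $(\nu,V)$ gives a homomorphism $\Z^a \times H \to \Z/m\Z$, whose kernel contains no fixed nonzero element. Hence the kernel projects isomorphically onto a full-rank lattice in $\Z^a$ whose minimal distance tends to infinity.

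The Voronoi cell $\Omega$ of this lattice is convex and contains a ball of radius tending to infinity. The tiles contained in $\operatorname{int}(\Omega) \times H$ therefore map injectively onto a proportion $1-o(1)$ of the image of the homomorphism. Repeating this in each coset of the image gives $S$.

If $p$ is unbounded we are done. If $p$ is bounded, take the largest $w \leq m$ for which a suitable $S$ exists; we have shown that it tends to infinity. All choices can be made as functions of $\nu$ and $\Lambda$, so they are parameters.
\end{proof}

\begin{lemma}[Size of a Frobenius variety]\label{size-lem}
Let $\Lambda$ be a box and let $\rho := \trdeg(x_\Lambda/\FF_0)$. Then there is a parameter $W \supset V(F)$ which is a Frobenius variety of bounded complexity, with $|W| \leq q^{\rho/|\Lambda| + o(1)}$. In particular $\delta \leq \rho/|\Lambda|$.
\end{lemma}

\begin{proof}
Let $Q_1,\ldots,Q_l$ be a Gr\"obner basis, for a graded monomial order, of the ideal of $x_\Lambda$ over $\FF_0$. Put $W := \{v \in F^n: Q_i(v_\Lambda) = 0 \text{ for all } i\}$. As a polynomial in $v$, each $Q_i(v_\Lambda)$ has degree $o(q)$. So $V(F) \subset W$ by Lemma \ref{gen-lem}. Division by the $Q_i$ shows that, for every $D \geq 1$, the polynomials of degree at most $D$ in $v_\Lambda$ give a space of functions on $W$ of dimension $O(D^\rho)$.

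Take $w,S$ from Lemma \ref{tile-lem}. The functions on $W$ are spanned by monomials in $v$ with all exponents less than $q$. Expand the exponents in base $p$. For each $s \in S$, the digits in the positions $s + \Lambda + [0,w)$ contribute a factor which is $\sigma_s$ applied to a monomial of degree $O(p^w)$ in $v_\Lambda$. There are at most $q^{n\eta}$ choices for the remaining digits. Hence
$$ |W| \leq q^{n\eta} \, O(p^{w\rho})^{|S|}.$$
Now $|S| \leq m/(w|\Lambda|)$ and $p^w \to \infty$, while $\eta$ is arbitrary. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm} assuming Proposition \ref{limit-prop}]
Suppose the theorem fails for some $n,d,\eps$, and let $(F_\nu,\CC_\nu)$ be a counterexample with $C = \nu$. Call a set of pairs $(\nu,V)$ \emph{coverable} if there is a $C$ such that, for all $\nu \geq C$, the corresponding subfamily of $\CC_\nu$ can be enclosed in Frobenius varieties of complexity at most $C$ and total size at most $Cq^\eps|P_\nu|$. The coverable sets form a proper ideal, which contains every set on which $q$ is bounded. Choose $\VV$ containing no coverable set.

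By Proposition \ref{limit-prop} and Lemma \ref{size-lem}, there is a parameter $W \supset V(F)$ which is a Frobenius variety of bounded complexity, with $|W| \leq q^{\delta + \eps/2}$. By Lemma \ref{few-lem}, on some member of $\VV$ it takes at most $q^{\eps/2-\delta}|P|$ values for each $\nu$. So $\VV$ contains a coverable set, a contradiction.
\end{proof}

\section{The formal case}\label{formal-sec}

We first prove an algebraicity statement in which no finite fields appear. It uses the notions of Taylor field and arc from Appendix \ref{app}.

Let $J$ be a Taylor field of dimension $\rho$ and characteristic exponent $\varpi$, and let $y \in J^N$ be a tuple that includes a system of coordinates $z$. The Taylor series $y(Z) := \T y$ parametrizes a formal germ of dimension $\rho$ in $\A^N$. We say that an arc $\phi: J \to L[[t]]$ has \emph{degree at most $d$} if
\begin{itemize}
\item the coefficients of $\phi(y)$ lie in a finitely generated extension of $J$;
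\item for every polynomial $Q$ over $L$, the series $Q(\phi(y))$ is either zero or of order at most $d \deg Q$.
\end{itemize}

\begin{proposition}[Algebraicity]\label{formal-prop}
Let $J_0$ be the subfield of those $a \in J$ with $\phi(a) = a$ for every arc $\phi$ of degree at most $d$. Then $\trdeg(y/J_0) \leq \rho$.
\end{proposition}

For $k,M \geq 1$, let $E^M_k$ be the space of polynomials $Q$ over $J$, of degree at most $M$, such that $Q(y(Z))$ has order at least $k$. It is defined by at most $k^\rho$ linear conditions. The first step is to show that high order contact with the germ persists along a curve.

\begin{lemma}\label{step-lem}
For every arc $\phi: J \to L[[t]]$ of degree at most $d$ there is a constant $c$ such that, for all $k$ and $M$, the space $E^M_{ck+dM}$ lies in the $L((t))$-span of $\phi(E^M_k)$.
\end{lemma}

\begin{proof}
By \eqref{arc-eq} we may take $L$ finitely generated over $J$. For some $e$, the map $\T$ extends to a homomorphism $\T: L \to \bar L[[U]]$ lifting the inclusion of $L$ in $\bar L$, where $Z_i = U_i^{\varpi^e}$. To construct it, send each element of a transcendence basis to itself, use Hensel's lemma on the separable part, and take roots on the purely inseparable part.

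Put $\xi := \phi(z) - z$ and $\tilde\xi := \T\xi$, with $\T$ acting on coefficients. Thus $\tilde\xi - \xi$ vanishes when $t=0$ and when $U=0$. From $\phi(y) = y(\xi)$ and \eqref{iter-eq} we obtain $\T\phi(y) = y(Z + \tilde\xi)$.

Let $c := \varpi^{e\rho}$ and $Q \in E^M_{ck+dM}$. Then $Q(y(Z+\tilde\xi))$ lies in $(U,t)^{ck+dM}$, so its coefficients of $t^0,\ldots,t^{dM}$ lie in $(U)^{ck}$. Let $\sum_i u_i t^i$ be the vector of all monomials of degree at most $M$ in $\phi(y)$. Since $\phi$ has degree at most $d$, every $u_i$ is an $L$-linear combination of $u_0,\ldots,u_{dM}$. Applying $\T$ to these relations and pairing with the coefficients of $Q$, we find that the coefficient of every power of $t$ lies in $(U)^{ck}$. That is,
\begin{equation}\label{contact-eq}
Q(y(\xi + Z')) \in (U)^{ck}, \qquad \text{where } Z' := Z + \tilde\xi - \xi.
\end{equation}

Let $L' := \bar L((t))$, and consider the local homomorphism $L'[[Z]] \to L'[[U]]$ sending $Z$ to $Z'$. The quotient of $\bar L[[U,t]]$ by $(Z') + (U)^{c+1}$ is a finite $\bar L[[t]]$-module. It is generated by $c$ elements, because $Z' \equiv Z$ modulo $t$. So the corresponding quotient of $L'[[U]]$ has dimension at most $c$, and Nakayama's lemma gives $(U)^c \subset (Z')$ in $L'[[U]]$. Both rings are regular of dimension $\rho$, so the homomorphism is faithfully flat \cite[Theorem 23.1]{mat}. It now follows from \eqref{contact-eq} that $Q(y(\xi+Z)) \in (Z)^k$.

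By \eqref{iter-eq}, the series $y(\xi+Z)$ is obtained by applying $\phi$ to the coefficients of $y(Z)$. Thus $Q$ satisfies the images under $\phi$ of the linear equations defining $E^M_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{formal-prop}]
Let $\Omega \supset J$ be an uncountable algebraically closed field of larger cardinality than $J$. All subfields of $\Omega$ considered below have smaller cardinality than $\Omega$. A pair $(\iota,\iota')$ of embeddings $J \to \Omega$ is a \emph{step} if there are an arc $\phi$ of degree at most $d$ and an embedding of the compositum $J\phi(J)$ in $\Omega$ that sends $a$ to $\iota a$ and $\phi(a)$ to $\iota' a$, for all $a \in J$.

A sequence of steps $\iota_0,\ldots,\iota_l$, with $l \geq 0$, is a \emph{chain over a subfield $K$} if each $\iota_{i+1}J$ is algebraically independent of $K \cdot \iota_0 J \cdots \iota_i J$ over $\iota_i J$. If $K$ is not mentioned, it is the prime field. The \emph{endpoint} of the chain is $\iota_l y$. We make two observations.
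\begin{itemize}
\item[(a)] We have $\trdeg(\iota_l y/\iota_0 J) \leq \rho$. Indeed, by iterating Lemma \ref{step-lem} we find a constant $C$, independent of $M$, such that $\iota_0 E^M_{CM}$ lies in the span of $\iota_l E^M_1$ and so vanishes at $\iota_l y$. The Hilbert function of $\iota_l y$ over $\iota_0 J$ is therefore $O(M^\rho)$.
\item[(b)] For a chain over $K$, a polynomial over $K$ that vanishes at $\iota_{i+1}y$ also vanishes at $\iota_i y$. Indeed, setting $t=0$ shows that the locus of $\iota_{i+1}y$ over $\iota_i J$ contains the rational point $\iota_i y$. Its geometric components are conjugate, so they all contain this point. By independence, the polynomial vanishes on one of them.
\end{itemize}

Let $W(\iota)$ be the Zariski closure of the set of endpoints of chains starting at $\iota$. This construction commutes with automorphisms of $\Omega$, so all the sets $W(\iota)$ have the same Hilbert function. For any $K$, the chains over $K$ already give a dense set of endpoints. This is because any chain can be moved, by an automorphism fixing the algebraic closure of $\iota J$, to one that is independent of any given subfield over $\iota J$.

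A chain from $\iota$ to $\iota'$ can be continued by any chain starting at $\iota'$ over a large enough $K$. Hence $W(\iota') \subset W(\iota)$. Comparing Hilbert functions, we conclude that
\begin{equation}\label{inv-eq}
W(\iota') = W(\iota).
\end{equation}

Let $W := W(\mathrm{id})$. By (a), we may choose a chain from $\mathrm{id}$ to some $\iota$ for which $\trdeg(\iota y/J)$ is maximal. Continue it by any chain over a large enough $K \supset J$. By (b), the prime ideal over $J$ of the new endpoint is contained in that of $\iota y$, and by maximality the two are equal. So $W = W(\iota)$ is contained in the locus of $\iota y$ over $J$, and $\dim W \leq \rho$.

The coefficients of the reduced Gr\"obner basis of the ideal of $W$ are fixed by $\operatorname{Aut}(\Omega/J)$. Their $\varpi^e$-th powers therefore lie in $J$ for some $e$. Every arc of degree at most $d$ gives a step $(\mathrm{id},\iota')$, so by \eqref{inv-eq} these powers lie in $J_0$. Since $y \in W$, the claim follows.
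\end{proof}

\section{The general case}\label{general-sec}

We return to the setting of Section \ref{limit-sec} and prove Proposition \ref{limit-prop}.

\subsection{Short polynomials}
Let $\Lambda$ be a nonempty finite set of levels that are distinct in $\Gamma$. For $\tau \in \Lambda$, let $\tau^+ \in (\tau,\tau+m]$ be the next element of $\Lambda$ in cyclic order; thus $p^{\tau^+-\tau} \to \infty$. A polynomial over $F$ in variables $Y_\tau \in \A^n$, $\tau \in \Lambda$, is \emph{short} if its degree in each $Y_\tau$ is $o(p^{\tau^+-\tau})$.

The short polynomials that are parameters form a ring $R_\Lambda$, closed under partial differentiation. Let $K_\Lambda \subset \FF$ be the fraction field of $\{G(x_\Lambda): G \in R_\Lambda\}$. Equip it with the derivations $D$ that obey the chain rule
\begin{equation}\label{chain-eq}
D(G(x_\Lambda)) = \nabla G(x_\Lambda) \cdot Dx_\Lambda \qquad (G \in R_\Lambda).
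\end{equation}
They are closed under commutators. The map $D \mapsto Dx_\Lambda$ identifies them with the vectors over $K_\Lambda$ that annihilate $\nabla G(x_\Lambda)$ whenever $G(x_\Lambda)=0$. If $p$ is bounded, then every $G \in R_\Lambda$ is a sum $\sum_\alpha Y^\alpha G_\alpha^p$, with $G_\alpha \in R_\Lambda$ and with all entries of $\alpha$ less than $p$. In that case $K_\Lambda = K_\Lambda^p(x_\Lambda)$ and every derivation obeys \eqref{chain-eq}. So $K_\Lambda$ is always a Taylor field.

Suppose that $\Lambda \subset \Lambda'$. Replace each new variable $Y_{\tau'}$ by $Y_\tau^{p^{\tau'-\tau}}$, where $\tau$ is the preceding element of $\Lambda$. This maps $R_{\Lambda'}$ into $R_\Lambda$. It shows that $K_{\Lambda'} \leq K_\Lambda$, and that $x_{\Lambda' \setminus \Lambda}$ is constant in $K_\Lambda$.

For $A \subset \Lambda$ we freeze the conjugates outside $A$, and set
$$ K(A,\Lambda) := K_\Lambda / x_{\Lambda \setminus A}, \qquad f_\Lambda(A) := \dim K(A,\Lambda).$$
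By the previous paragraph,
\begin{equation}\label{order-eq}
K(A',\Lambda') \leq K(A,\Lambda) \qquad \text{if } A \subset A' \text{ and } \Lambda \subset \Lambda'.
\end{equation}
A derivation of $K(A,\Lambda)$ is determined by its values on $x_A$. Hence $f_\Lambda(A) \leq f_{\Lambda'}(A) \leq n|A|$.

The number $f_\Lambda(A)$ depends only on the images of $A$ and $\Lambda$ in $\Gamma$. Indeed, for bounded $p$, replacing $\tau$ by $\tau-1$ replaces $K_\Lambda$ by the finite extension $K_\Lambda(x_\tau^{1/p})$. Applying $\sigma_s$ also shows that $f_{\Lambda+s}(A+s) = f_\Lambda(A)$.

For finite sets $A,B \subset \Gamma$ we now define
$$ f(A) := \max_{\Lambda \supset A} f_\Lambda(A), \qquad g(A) := n|A| - f(A),$$
and $g(A \mid B) := g(A \cup B) - g(B)$. The maximum is attained for all sufficiently large $\Lambda$. By the properties of rank in \S\ref{rank-sec}, the function $g$ is integer valued, translation invariant and submodular, with $g(\emptyset)=0$ and $0 \leq g(\{\tau\} \mid B) \leq n$.

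The next lemma is where the polynomial method enters.

\begin{lemma}[Dimension count]\label{count-lem}
For every box $\Lambda$ we have $g(\Lambda) \geq (n-\delta)|\Lambda|$.
\end{lemma}

\begin{proof}
We first show that $j := \dim K_\Lambda$ is at most $\delta|\Lambda|$. Suppose not. Choose coordinates $z$ for $K_\Lambda$ among the entries of $x_\Lambda$. Choose $\eta>0$ and a parameter $X \ni x$ with $|X| < q^{(1-\eta)^2 j/|\Lambda|}$, and take $w,S$ from Lemma \ref{tile-lem}. We call the intervals $s+\tau+[0,w)$ \emph{windows}.

Introduce a $j$-tuple of variables $Z_s$ for each $s \in S$, to be evaluated at $\sigma_s z$. In this way polynomials in the $Z_s$ become functions on $F^n$. The number of monomials with all exponents less than $p^{(1-\eta)w}$ is at least
$$p^{(1-\eta)wj|S|} \geq q^{(1-\eta)^2 j/|\Lambda|}.$$
So some nonzero combination $G$ of them vanishes on $X$, and we may take $G$ to be a parameter.

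Expand the exponents in base $p$. This rewrites $G$ as a polynomial, of degree less than $p$ in each variable, in blocks of variables $Z_{s,i}$ $(0 \leq i < w)$, to be evaluated at $\sigma_{s+i}z$. We shall extract coefficients from this polynomial and differentiate it. These operations only lower the digits of exponents. If $u$ is the start of a window, all the resulting functions are therefore polynomials in $x_u$ of degree $O(p^{-\eta w}q) = o(q)$, and Lemma \ref{gen-lem}(ii) applies to them.

Order the blocks so that, for each $s$, larger values of $i$ come first. Evaluate the blocks at $x$ one at a time, and let $Z_{s,i}$ be the block at which the polynomial first becomes zero. The coefficient $G_1$ of a suitable monomial in the later blocks then vanishes at $x$, but is a nonzero polynomial in $Z_{s,i}$ once the earlier blocks are evaluated. The block and the monomial can be taken to be parameters: list the coefficients that occur at every stage, last stage first, and find the first one that does not vanish at $x$.

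Since all degrees are less than $p$, some iterated derivative of $G_1$ in the variables $Z_{s,i}$ is nonzero at $x$. List the derivatives by increasing order, take the first that is nonzero at $x$, and omit one differentiation. We obtain a parameter $G_2$ that vanishes at $x$, has nonzero gradient in $Z_{s,i}$ there, and does not involve $Z_{s,i'}$ for $i'<i$.

Now write $G_2$ in the variables $Y_\lambda$, $\lambda \in \Lambda+s+i$, by expressing the conjugate $x_u$ as $x_\lambda^{p^{u-\lambda}}$ for $\lambda \leq u < \lambda^+$. The window containing $\lambda^+$ contributes nothing to the degree in $Y_\lambda$, because its digits below $i$ are absent. Summing over the preceding windows, we see that this degree is $O(p^{-\eta w}p^{\lambda^+-\lambda})$. So the polynomial is short. All blocks other than $Z_{s,i}$ have become $p$-th powers, so its gradient is the gradient in $Z_{s,i}$. Applying $\sigma_{-s-i}$, we obtain an element of $R_\Lambda$ that vanishes at $x_\Lambda$ and whose gradient there is nonzero and supported on $z$. This contradicts \eqref{chain-eq}, since $Dz$ can be prescribed arbitrarily.

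Thus $\dim K_\Phi \leq \delta|\Phi|$ for every box $\Phi$. Choose $\Lambda'$ with $f(\Lambda) = f_{\Lambda'}(\Lambda)$, and tile $\Gamma$ by translates $\Lambda+s$. For any $\eta>0$ there is a box $\Phi$ such that at least $(1-\eta)|\Phi|/|\Lambda|$ tiles satisfy $\Lambda'+s \subset \Phi$. Each of these has $f_\Phi(\Lambda+s) \geq f(\Lambda)$. The function $f_\Phi$ is monotone and supermodular with $f_\Phi(\emptyset)=0$, so
$$ (1-\eta) \frac{|\Phi|}{|\Lambda|} f(\Lambda) \leq f_\Phi(\Phi) \leq \delta|\Phi|.$$
Letting $\eta \to 0$ gives the claim.
\end{proof}

Call a pair $(\Lambda,B)$ of disjoint finite subsets of $\Gamma$ \emph{closed} if
$$ g(\Lambda \mid B \cup \{\tau\}) = g(\Lambda \mid B) \qquad \text{for all } \tau \in \Gamma \setminus \Lambda.$$

\begin{lemma}[Existence of closed pairs]\label{closed-lem}
For every $\eta>0$ there is a closed pair $(\Lambda,B)$ such that $\Lambda$ is a box and $g(\Lambda \mid B) \geq (n - \delta - 2n\eta)|\Lambda|$.
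\end{lemma}

\begin{proof}
Let $h$ be the infimum of $g(\Lambda)/|\Lambda|$ over all boxes; then $h \geq n-\delta$ by Lemma \ref{count-lem}. Choose a box with $g(\Lambda) \leq (h+\eta)|\Lambda|$. Starting from $B = \emptyset$, add elements of $\Gamma \setminus \Lambda$ to $B$ one at a time, for as long as this decreases the non-negative integer $g(\Lambda \mid B)$. We arrive at a closed pair for which
$$ I := g(\Lambda) - g(\Lambda \mid B) \geq |B|.$$
It suffices to show that $I \leq 2n\eta|\Lambda|$.

Tile $\Gamma$ by translates $\Lambda+s$. Take a box $\Phi$, all but an arbitrarily small proportion of which is covered by \emph{interior} tiles, meaning tiles $\Lambda+s$ such that every tile meeting $(\Lambda \cup B)+s$ lies in $\Phi$. Give the tiles in $\Phi$ independent uniform labels in $[0,1]$, and order them by their labels.

If an interior tile $\Lambda+s$ has label $u$, then each point of $B+s$ lies in an earlier tile with probability $u$. For $B' \subset B$ we have $g(\Lambda \mid B') \leq g(\Lambda \mid B) + n|B \setminus B'|$. By submodularity, the expected value of $g(\Lambda+s \mid \text{earlier tiles})$, given $u$, is therefore at most
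$$ g(\Lambda) - \max\big(0, I - n(1-u)|B|\big) \leq g(\Lambda) - I\max\big(0, 1-n(1-u)\big).$$
The integral of the right-hand side over $u$ is $g(\Lambda) - I/(2n)$. Sum over the tiles, allowing $n$ for each point of $\Phi$ outside the interior tiles. Since $g(\Phi) \geq h|\Phi|$, we obtain in the limit $h|\Lambda| \leq g(\Lambda) - I/(2n)$, as required.
\end{proof}

\subsection{Moving one conjugate at a time}
The point $x$ is a smooth point of $V$, so some $r$ of the ambient coordinates are local coordinates there. Increasing one of them by $t$ and holding the others fixed gives a \emph{coordinate curve} $x(t) \in F[[t]]^n$. It is a smooth branch of a linear section of $V$. By Bezout's theorem, a polynomial of degree $M$ vanishes on it either identically or to order at most $dM$. By the implicit function theorem, its coefficients, viewed in $\FF$, lie in a finitely generated field.

Let $\Lambda \subset \Gamma$ be finite with $0 \in \Lambda$, and let $\tau \in \Lambda$. For a short polynomial $H$, not necessarily a parameter, let $\phi_\tau H \in \FF[[t]]$ be the series obtained by substituting $(\sigma_\tau x)(t)$ for $Y_\tau$, and $x_\lambda$ for every other $Y_\lambda$. Here $\sigma_\tau$ acts on the coefficients of $x(t)$.

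\begin{lemma}\label{flow-lem} \leavevmode
\begin{itemize}
\item[(i)] If $\tau \in A \subset \Lambda$, then $G(x_\Lambda) \mapsto \phi_\tau G$ induces an arc $\phi_\tau$ of $K(A,\Lambda)$.
\item[(ii)] Let $a \in \FF$. Suppose that for every $\tau \in \Gamma$ there are $A$ and $\Lambda$ as in (i) such that $a \in K(A,\Lambda)$ and $\phi_\tau(a) = a$ for each coordinate curve. Then $a \in \FF_0$.
\end{itemize}
\end{lemma}

\begin{proof}
We compare $\phi_\tau H$ with the series $\hat H(t) := H\big((x(t)^{p^\lambda})_{\lambda \in \Lambda}\big) \in F[[t]]$, in which all the conjugates move together. In $H$, substitute $X^{p^\lambda}$ for $Y_\lambda$ when $\lambda<\tau$, substitute $(\sigma_\tau x)(u)$ for $Y_\tau$, and substitute $x_\lambda$ for $Y_\lambda$ when $\lambda>\tau$. The result is a series $\sum_k H_k(X)u^k$, and by shortness $\deg H_k = o(p^\tau)$. (When $\tau=0$ the $H_k$ are constants.) We have
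$$ \phi_\tau H = \sum_k H_k(x) t^k, \qquad \hat H(t) \equiv \sum_k H_k(x(t)) \, t^{kp^\tau} \pmod{t^{p^{\tau^+}}}.$$
Each $H_k(x(t))$ is zero or has order $o(p^\tau)$. If it is zero for every fixed $k$, then $p^{-\tau}\operatorname{ord}\hat H \to \infty$. Otherwise $\operatorname{ord}\hat H = kp^\tau + \operatorname{ord} H_k(x(t))$ for the first $k$ at which it is nonzero. We conclude:
\begin{itemize}
\item[(a)] if $\hat H = 0$, then $\phi_\tau H = 0$;
\item[(b)] if $\phi_\tau H = 0$, then $p^{-\tau}\operatorname{ord}\hat H$ is not a fixed number. Indeed, it either tends to infinity or exceeds a fixed integer by a nonzero amount $o(1)$.
\end{itemize}

If $G \in R_\Lambda$ and $G(x_\Lambda)=0$, then $\hat G = 0$ by Lemma \ref{gen-lem}(i). So by (a), $\phi_\tau$ is a well defined homomorphism on $K_\Lambda$. In characteristic $p$ it extends to $K(A,\Lambda)$, because it fixes $x_{\Lambda \setminus A}$, and it is automatically an arc. In characteristic zero, differentiate the identity $\phi_\tau G = 0$. The velocity vector of $\phi_\tau(x_\Lambda)$ is supported on $A$ and annihilates $\phi_\tau(\nabla G(x_\Lambda))$ for all such $G$. It is therefore in the span of the vectors $\phi_\tau(Dx_\Lambda)$, with $D$ among the derivations of $K(A,\Lambda)$. By \eqref{chain-eq} and the criterion in \S\ref{arc-sec}, $\phi_\tau$ is an arc. This proves (i).

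In (ii) we may replace $a$ by $a^{\varpi^e}$ whenever convenient. So we may assume that $a \in K_\Lambda \subset K_{\{0\}}$. Then $a$ is determined by $x$, and $a = \alpha(x)$, where $\alpha$ is a rational function on $V$, depending only on $(\nu,V)$, that is a ratio of polynomials of degree $o(q)$. If $\alpha$ is constant, then $a \in \FF_0$.

Otherwise write $\alpha = \beta^{p^\kappa}$ with $\beta$ not a $p$-th power. Then $p^\kappa = o(q)$ and $d\beta \neq 0$. We claim that $d\beta(x) \neq 0$. To see this, wedge $d\beta$ with $r-1$ coordinate differentials to get a nonzero $r$-form on the normalization of the projective closure of $V$. Its polar divisor has degree $o(q)$. The degree of the canonical divisor is bounded above, by adjunction for a birational projection to a hypersurface. So the divisor of zeros also has degree $o(q)$, and contains only $o(q^r)$ points of $V(F)$. This proves the claim. It follows that $\alpha - a$ has order exactly $p^\kappa$ along some coordinate curve.

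Let $\tau \in \Gamma$ be the class of the level $\kappa$. Since $p^\kappa = o(q)$, the ratio $p^\kappa/p^\tau$ is a fixed number. Take $A$ and $\Lambda$ as in the hypothesis for this $\tau$. After raising $a$ to a further power, which does not change $\tau$, we have $a = G_1(x_\Lambda)/G_2(x_\Lambda)$ with $G_1,G_2 \in R_\Lambda$. By Lemma \ref{gen-lem}(i), this ratio defines the same rational function $\alpha$ on $V$. The short polynomial $H := G_1 - aG_2$ then has $\phi_\tau H = 0$ and $\operatorname{ord}\hat H = p^\kappa$. This contradicts (b).
\end{proof}

\begin{proposition}[Closed pairs give equations]\label{closed-prop}
If $(\Lambda,B)$ is closed and $0 \in \Lambda$, then $\trdeg(x_\Lambda/\FF_0) \leq n|\Lambda| - g(\Lambda \mid B)$.
\end{proposition}

\begin{proof}
Put $y := x_\Lambda$ and
$$\rho := n|\Lambda| - g(\Lambda \mid B) = f(\Lambda \cup B) - f(B).$$
For large $\Lambda'$, this is the rank of $y$ in $K := K(\Lambda \cup B,\Lambda')$. Let $J \leq K$ be the field given by Lemma \ref{jet-lem}. By Proposition \ref{formal-prop}, it suffices to show that $J_0 \subset \FF_0$. We check the hypothesis of Lemma \ref{flow-lem}(ii).

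If $\tau \in \Lambda$, then the arc $\phi_\tau$ of $K$ restricts to an arc of $J$ of degree at most $d$. So it fixes $J_0$.

If $\tau \notin \Lambda$, put $K' := K(\Lambda \cup B \cup \{\tau\},\Lambda'')$ with $\Lambda'' \supset \Lambda'$ large. Then $K' \leq K$ by \eqref{order-eq}. Since $(\Lambda,B)$ is closed, the rank of $y$ in $K'$ is again $\rho$. So $J \leq K'$ by Lemma \ref{jet-lem}. The arc $\phi_\tau$ of $K'$ restricts to an arc of $J$ that fixes $y$. By \eqref{arc-eq} it fixes all of $J$.
\end{proof}

Proposition \ref{limit-prop} follows at once from Lemma \ref{closed-lem} and Proposition \ref{closed-prop}. This completes the proof of Theorem \ref{main-thm}.

\section{Variants}\label{variants-sec}

\subsection{Maximal functions}

\begin{proof}[Proof of Corollary \ref{max-cor}]
Apply Theorem \ref{main-thm} to any subfamily $\CC' \subset \CC$, and sum the hypothesis over the $W_i$. This gives
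\begin{equation}\label{sub-eq}
|\CC'| \ll A q^{\eps-1} \Big| \bigcup_{\gamma \in \CC'} \gamma(F) \Big|,
\end{equation}
which contains the first claim. Now let $\CC'$ consist of the curves with $\sum_{v \in \gamma(F)} |f(v)| \geq \lambda$. Their union lies in $\{f^* \geq \lambda\}$. Integrating \eqref{sub-eq} against $n\lambda^{n-1}\,d\lambda$, we bound the left-hand side of \eqref{max-eq} by $O(Aq^{\eps-1}\|f^*\|_{\ell^n}^n)$. Theorem \ref{eot-thm} finishes the proof.
\end{proof}

\subsection{Three dimensions}

\begin{proof}[Proof of Theorem \ref{eh-thm}]
Suppose that $(F_\nu,\CC_\nu)$ is a counterexample with $c_\eps = 1/\nu$ for each $\nu$. Call a set of pairs $(\nu,\gamma)$ \emph{small} if, for some $C$, it contains at most $Cq^{\eps-1}|P_\nu|$ lines for each $\nu \geq C$. The small sets form a proper ideal, and we choose $\VV$ to contain none of them. Then $\nu \to \infty$ and hence $q \to \infty$ along $\VV$, so the preceding sections apply. We have
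\begin{equation}\label{delta-eq}
\delta \leq 3 - \eps - \lim 1/\ell.
\end{equation}

Let $j := f(\{0\})$. Lemma \ref{count-lem} gives $j \leq \delta < 3$. Also $j \geq 1$, because $\phi_0$ is a nonconstant arc of every $K(\{0\},\Lambda)$.

Suppose that $j=1$. By \eqref{arc-eq}, the direction of $\gamma$ is $Dx$, where $D$ spans the derivations of $K(\{0\},\Lambda)$. So $\gamma$ is determined by $x$, and is a parameter. As $\delta \geq 1$, Lemma \ref{few-lem} produces a small member of $\VV$, a contradiction.

Hence $j=2$ and $g(\{0\})=1$. Let $H := \{\tau \in \Gamma: g(\{0,\tau\}) = 1\}$. By submodularity and translation invariance, $H$ is a subgroup, and $g(A)=1$ for all nonempty finite $A \subset H$. Lemma \ref{count-lem} gives $\delta \geq 3 - 1/|\Lambda|$ for every box $\Lambda \subset H$. So $H$ is finite, say of order $h$, and
\begin{equation}\label{h-eq}
\delta \geq 3 - 1/h.
\end{equation}
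For $\tau \notin H$ we have $g(H \cup \{\tau\}) = 2$. So $(H,\emptyset)$ is closed, and Proposition \ref{closed-prop} gives
\begin{equation}\label{tr-eq}
\trdeg(x_H/\FF_0) \leq 3h-1.
\end{equation}

Suppose that $h=1$. Then $\gamma$ lies in a surface of bounded degree that is a parameter. Such a surface contains $O(q)$ lines of $\CC$: for planar components this is the hypothesis, and the lines on any other component form a family of dimension at most one and of bounded degree. Since $\delta \geq 2$, Lemma \ref{few-lem} again produces a small member of $\VV$.

So $h \geq 2$. By \eqref{delta-eq} and \eqref{h-eq} we have $h<\ell$, and so $h$ is coprime to $m$. This is impossible if $p$ is unbounded, since then $H$ is a subgroup of $\tilde\Gamma$. If $p$ is bounded, the preimage of $H$ in $\tilde\Gamma$ contains $\Z$ with index $h$. It is torsion free, because the order of a torsion element would divide both $h$ and $m$. It is therefore generated by a level $\theta$ with $h\theta=1$.

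Put $\sigma := \sigma_\theta$ and $E := \FF_0(x,\sigma x,\ldots,\sigma^{h-1}x)$. The map $\sigma^h$ is the $p$-th power map, and $\sigma E \subset E$. Since $\FF_0$ is perfect,
$$ p^{\trdeg(x_H/\FF_0)} = [E:E^p] = [E:\sigma E]^h.$$
Thus $h$ divides $\trdeg(x_H/\FF_0)$, which by \eqref{tr-eq} is then at most $2h$. Lemma \ref{size-lem} gives $\delta \leq 2$, contradicting \eqref{h-eq}.
\end{proof}

\subsection{Questions}
Our argument leaves the following points open.
\begin{itemize}
\item The proof is by compactness and gives no value for $C_{n,d,\eps}$. How fast must the complexity grow as $\eps \to 0$?
\item Can the factor $|F|^{-\eps}$ be removed from Theorem \ref{eh-thm}?
\item Is there an inverse theorem over the rings $F[x]/x^k$ and $\Z/p^k\Z$ considered in \cite{eot}, uniform in $k$? We obtain nothing for these rings, or for tubes in $\R^n$.
\end{itemize}

\appendix

\section{Review of differential algebra}\label{app}

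This appendix sets up a language for Taylor expansion that works in every characteristic. For $p$-bases, see \cite[\S 26]{mat}.

\subsection{Taylor fields and arcs}\label{arc-sec}
A \emph{Taylor field} is a field $K$ with a finite-dimensional $K$-vector space $\dd$ of derivations, closed under commutators. In characteristic $p$ we require that $[K:K^p]<\infty$ and that $\dd$ consist of all derivations. We write $\dim K := \dim \dd$, and refer to the elements of $\dd$ simply as the derivations of $K$. In characteristic $p$, a finite extension of $K$ has the same dimension as $K$.

A tuple $z \in K^j$ is a system of \emph{coordinates} if $D \mapsto Dz$ is an isomorphism $\dd \to K^j$. In characteristic $p$ this means that $z$ is a $p$-basis. Coordinates determine a homomorphism $\T: K \to K[[Z]]$ that lifts the identity and has $\T z = z+Z$.
\begin{itemize}
\item In characteristic zero, the basis $D_i$ dual to $z$ commutes, and we take $\T := \exp(\sum_i Z_iD_i)$.
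\item In characteristic $p$, there is exactly one such homomorphism. Modulo $(Z_1^{p^e},\ldots,Z_j^{p^e})$ it must fix $K^{p^e}$, and $K$ is generated over $K^{p^e}$ by $z$, subject only to the relations specifying $z_i^{p^e}$.
\end{itemize}
In both cases, letting $\T$ act on coefficients, we have
\begin{equation}\label{iter-eq}
\T\big((\T a)(Z')\big) = (\T a)(Z+Z').
\end{equation}

Let $L \supset K$ be a field. An \emph{arc} is a homomorphism $\phi: K \to L[[t]]$ that lifts the inclusion and satisfies
\begin{equation}\label{arc-eq}
\phi(a) = (\T a)(\phi(z)-z) \qquad (a \in K).
\end{equation}
In characteristic $p$, condition \eqref{arc-eq} is automatic, by the argument just given. In characteristic zero, it holds if and only if $\frac{d}{dt} \circ \phi$ lies in the $L((t))$-span of the maps $\phi \circ D$ with $D \in \dd$. Indeed, this condition says that $\phi(a)' = \sum_i \phi(z_i)'\phi(D_ia)$, and then the two sides of \eqref{arc-eq} agree to every order, by induction. In particular, the notion of arc does not depend on $z$.

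We write $K_1 \leq K$ if $K_1 \subset K$ and every derivation of $K$ restricts on $K_1$ to a $K$-linear combination of derivations of $K_1$. In characteristic $p$ the second condition is automatic. This relation is transitive, and an arc of $K$ restricts to an arc of $K_1$.

\subsection{Rank}\label{rank-sec}
An element of $K$ is \emph{constant} if it is killed by $\dd$ (in characteristic zero) or lies in $\bigcap_e K^{p^e}$ (in characteristic $p$). If $K_1 \leq K$, then constants of $K_1$ are constants of $K$.

For a finite tuple $y$ in $K$, we define the Taylor field $K/y$ obtained by \emph{freezing} $y$. In characteristic zero it is $K$ with the derivations that kill $y$. In characteristic $p$ it is $K(y^{1/p^\infty})$. Then $K \leq K/y$. Moreover, if $K \leq K'$ and $y$ is constant in $K'$, then $K/y \leq K'$.

Freezing a constant changes nothing, and freezing a nonconstant element lowers the dimension by one. (In characteristic $p$, a nonconstant element has the form $b^{p^e}$ with $b$ a member of a $p$-basis.) Since constants remain constant after further freezing, the \emph{rank}
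$$ \rk_K(y) := \dim K - \dim K/y $$
is monotone and submodular, and increases by at most one with each entry of $y$. In characteristic $p$ it is unchanged by finite extensions of $K$.

The following lemma describes the image of a germ under the map $y$. In characteristic $p$ it is a variant of the closure studied by Deveney and Mordeson \cite{dm}.

\begin{lemma}[Projection lemma]\label{jet-lem}
Let $y$ be a finite tuple in a Taylor field $K$, and let $\rho := \rk_K(y)$. There is a Taylor field $J \leq K$ of dimension $\rho$ that contains $y$, has coordinates among the entries of $y$, and has the following property: if $K' \leq K$ contains $y$ and $\rk_{K'}(y) = \rho$, then $J \leq K'$.
\end{lemma}

\begin{proof}
In characteristic zero, take a subtuple $z$ of $y$ of length and rank $\rho$, and complete it to coordinates $(z,z')$. The dual derivations $D_{z'}$ kill $y$, and hence all the iterated derivatives $D_z^\alpha y$. Let $J$ be the field generated by these derivatives, equipped with the span of the $D_z$. Then $J \leq K$. The tuple $z$ also has rank $\rho$ in $K'$, so the same construction gives $J' \leq K'$ with coordinates $z$. Since $J' \leq K$, the derivations $D_z$ of $K$ restrict to those of $J'$. Hence $J = J'$.

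In characteristic $p$, consider the decreasing fields $K_e := K^{p^e}(y)$. The largest size of a subtuple of $y$ that is $p$-independent in $K_e$ is nondecreasing in $e$. Choose $e_0$ and such a subtuple $z$ that achieve the maximum. For $e \geq e_0$, the entries of $y$ lie in $K_e^p(z) = K^{p^{e+1}}(z,y^p)$. Iterating this, we find that
$$ K_{e+1} = K^{p^{e+1}}(z) \qquad (e \geq e_0).$$
So $y$ is constant in $K/z$, and $\rho = \rk_K(z)$. Computing the latter in $K_{e_0}$, over which $K$ is finite, we see that $z$ has length $\rho$.

Let $K_\infty := \bigcap_e K_e$. For every $e \geq e_0$, each $a \in K_\infty$ has an expansion $a = \sum_\alpha c_\alpha^p z^\alpha$, with $c_\alpha \in K_e$ and with all entries of $\alpha$ less than $p$. The expansion is unique in $K_{e_0}$, so $c_\alpha \in K_\infty$. Let $J$ be the smallest subfield of $K_\infty$ that contains $y$ and is closed under the maps $a \mapsto c_\alpha$. It has $p$-basis $z$.

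Finally, $z$ is $p$-independent in the smaller field $(K')^{p^{e_0}}(y)$, and has length $\rk_{K'}(y)$. It can therefore be used in the same construction for $K'$. So $K'_\infty$ is a subfield of $K_\infty$ that contains $y$ and is closed under the maps $a \mapsto c_\alpha$. Hence $J \subset K'$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bombieri}
E. Bombieri, \emph{Counting points on curves over finite fields (d'apr\`es S. A. Stepanov)}, S\'eminaire Bourbaki 1972/73, Exp. 430.

\bibitem{campana}
F. Campana, \emph{Connexit\'e rationnelle des vari\'et\'es de Fano}, Ann. Sci. \'Ecole Norm. Sup. \textbf{25} (1992), 539--545.

\bibitem{dm}
J. Deveney, J. Mordeson, \emph{Subfields and invariants of inseparable field extensions}, Canad. J. Math. \textbf{29} (1977), 1304--1311.

\bibitem{dvir}
Z. Dvir, \emph{On the size of Kakeya sets in finite fields}, J. Amer. Math. Soc. \textbf{22} (2009), 1093--1097.

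\bibitem{eh}
J. S. Ellenberg, M. Hablicsek, \emph{An incidence conjecture of Bourgain over fields of positive characteristic}, Forum Math. Sigma \textbf{4} (2016); arXiv:1311.1479.

\bibitem{eot}
J. S. Ellenberg, R. Oberlin, T. Tao, \emph{The Kakeya set and maximal conjectures for algebraic varieties over finite fields}, Mathematika \textbf{56} (2010), 1--25.

\bibitem{gk}
L. Guth, N. H. Katz, \emph{Algebraic methods in discrete analogs of the Kakeya problem}, Adv. Math. \textbf{225} (2010), 2828--2839.

\bibitem{gz-ruled}
L. Guth, J. Zahl, \emph{Algebraic curves, rich points, and doubly-ruled surfaces}, Amer. J. Math. \textbf{140} (2018), 1187--1229.

\bibitem{gz-wolff}
L. Guth, J. Zahl, \emph{Polynomial Wolff axioms and Kakeya-type estimates in $\R^4$}, Proc. London Math. Soc. \textbf{117} (2018), 192--220.

\bibitem{hr-frob}
E. Hrushovski, \emph{The elementary theory of the Frobenius automorphisms}, arXiv:math/0406514.

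\bibitem{hr-dim}
E. Hrushovski, \emph{On pseudo-finite dimensions}, Notre Dame J. Formal Logic \textbf{54} (2013), 463--495.

\bibitem{kieffer}
J. C. Kieffer, \emph{A generalized Shannon--McMillan theorem for the action of an amenable group on a probability space}, Ann. Probab. \textbf{3} (1975), 1031--1037.

\bibitem{lw}
S. Lang, A. Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. \textbf{76} (1954), 819--827.

\bibitem{mat}
H. Matsumura, \emph{Commutative Ring Theory}, Cambridge University Press, 1986.

\bibitem{mt}
G. Mockenhaupt, T. Tao, \emph{Restriction and Kakeya phenomena for finite fields}, Duke Math. J. \textbf{121} (2004), 35--74.

\bibitem{nadel}
A. M. Nadel, \emph{The boundedness of degree of Fano varieties with Picard number one}, J. Amer. Math. Soc. \textbf{4} (1991), 681--692.

\bibitem{tao4}
T. Tao, \emph{A new bound for finite field Besicovitch sets in four dimensions}, Pacific J. Math. \textbf{222} (2005), 337--363.

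\bibitem{walsh}
M. N. Walsh, \emph{Concentration estimates for algebraic intersections}, arXiv:1906.05843.

\bibitem{wolff}
T. Wolff, \emph{Recent work connected with the Kakeya problem}, Prospects in Mathematics (Princeton, NJ, 1996), 129--162, Amer. Math. Soc., 1999.

\end{thebibliography}
\end{document}
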